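\documentclass[11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{itheorem}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\bfN}{\mathbf N}
\newcommand{\bfV}{\mathbf V}
\newcommand{\bk}{\mathbf k}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\sA}{\mathscr A}
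\newcommand{\sG}{\mathscr G}
\newcommand{\sE}{\mathscr E}
\newcommand{\LT}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}

\title{On the global geometry of elliptic Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The elliptic Coulomb branch, recently defined by Webster, is a symplectic variety which models the vacua of a 5-dimensional gauge theory on a torus. Unlike its rational and $K$-theoretic relatives, it need not be affine. For a simple gauge group, we prove that its ring of global functions is finitely generated and that only three things can happen: the functions are constant, they form a completely integrable system with abelian varieties as fibers, or they give a birational map to an affine symplectic variety.

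We then determine which case occurs, for every representation of an exceptional group or of a classical group of rank at least 9. The birational cases are exactly the theories which Jefferson, Kim, Vafa and Zafrir predict to have a 5-dimensional superconformal fixed point. The integrable cases are exactly their marginal theories, at suitable values of the coupling. The proofs use the recently established existence of good minimal models.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simple complex algebraic group of rank $r$, let $\bfN$ be a representation of $G$, and let $E$ be an elliptic curve. The Coulomb branch of Braverman, Finkelberg and Nakajima \cite{BFN} is an affine symplectic variety of dimension $2r$, fibered over $\LT/W$. Webster \cite{Web} describes it by explicit blowups over the root and weight hyperplanes. By making the same blowups over a product of copies of $E$, he obtains an {\bf elliptic Coulomb branch} $\M$. This variety is meant to be the moduli space of vacua of a 5-dimensional gauge theory compactified on $E$.

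Locally over its base, $\M$ looks like a BFN Coulomb branch. The base is now projective, however, and $\M$ may have no non-constant functions at all. This paper is about two questions which the local picture cannot answer:
\begin{enumerate}
\item What are the global functions on $\M$, and how far is $\M$ from being affine?
\item Gauge theories in dimension 5 are not renormalizable, and only a few are expected to come from a superconformal field theory. Can one see from the variety $\M$ which ones do?
\end{enumerate}

The list of such theories has a long history in physics. Seiberg \cite{Sei} found fixed points for $SL(2)$ with at most 7 doublets. Intriligator, Morrison and Seiberg \cite{IMS} proposed that a fixed point requires convexity of the {\bf prepotential}
\begin{equation}\label{eq:IMS}
\cF(\phi)=\frac1{12}\Big(\sum_{\text{roots }\alpha}|\alpha(\phi)|^3-\sum_{\text{weights }\chi}|\chi(\phi)|^3\Big)+\frac{\kappa}{6}\operatorname{tr}\phi^3,\qquad \phi\in\LT_\R .
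\end{equation}
The Chern--Simons level $\kappa$ is present only in type $A_r$ with $r\geq2$. Convexity turned out to be too restrictive. Jefferson, Kim, Vafa and Zafrir \cite{JKVZ} proposed several weaker conditions, one of which is positivity of $\cF$, and listed the theories satisfying them. They expect the marginal cases to be circle compactifications of 6-dimensional theories. Their conditions are conjectural necessary conditions, and evidence for existence has come mostly from string constructions, one family at a time; see \cite{BZ}.

We answer question (1) for all simple groups, and question (2) outside a finite list of theories of low rank. Along the way, we give:
\begin{enumerate}[label=(\alph*)]
\item A small extension of Webster's construction which includes the Chern--Simons level and the gauge coupling, together with a filtration of its structure sheaf by bundles of theta functions. Their Chern classes are the Hessians of $\cF$.
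\item A log Calabi--Yau compactification of $\M$ adapted to any given global function.
\item A geometric consequence of the convexity condition of \cite{IMS}. When $\cF$ is convex and non-zero, $\M$ is proper over its affinization, and its functions are counted by an elliptic monopole formula (Theorem~\ref{thm:convex}).
\end{enumerate}

Our first main result is an analogue, for these non-compact varieties, of Matsushita's theorem on fibrations of compact hyperk\"ahler manifolds \cite{Mat}.

\begin{itheorem}[Corollary~\ref{cor:fg} and Theorem~\ref{thm:trichotomy}]\label{ith:1}
For any $\bfN$, masses, level and coupling, the ring $\C[\M]$ is finitely generated, and $Y=\Spec\C[\M]$ has dimension $0$, $r$ or $2r$. If $Y$ is not a point, then $\M$ is isomorphic in codimension $1$ to a variety $\M'$ which has symplectic singularities and is projective over $Y$.
\begin{enumerate}
\item If $\dim Y=r$, then $\C[\M]$ is Poisson commutative and the general fiber of $\M'\to Y$ is a Lagrangian abelian variety.
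\item If $\dim Y=2r$, then $\M'\to Y$ is birational and $Y$ has symplectic singularities.
\end{enumerate}
\end{itheorem}

In particular, a single non-constant function forces the existence of at least $r$ independent ones. We call $\M$ {\bf trivial}, {\bf integrable} or {\bf superconformal} according to whether $\dim Y$ is $0$, $r$ or $2r$. The last name is justified by our second main result.

\begin{itheorem}[Theorem~\ref{thm:classification}]\label{ith:2}
Let $G$ be simply connected, and either exceptional or of rank at least $9$.
\begin{enumerate}
\item $\M$ is superconformal if and only if $\cF(\phi)>0$ for all $\phi\neq0$.
\item If $\cF\geq0$ and $\cF$ vanishes at a non-zero point, then for every choice of masses there is a coupling for which $\M$ is integrable.
\item If $\cF$ takes a negative value, then $\M$ is trivial.
\end{enumerate}
\end{itheorem}

Thus, in this range, the positivity criterion of \cite{JKVZ} is equivalent to an intrinsic property of $\M$. The resulting theories are listed in Table~\ref{table}. For example, $SL(n)$ with $n\geq 10$ and $N_f$ copies of $\C^n$ is superconformal exactly when $N_f+2|\kappa|\leq 2n+4$ and $N_f<2n+4$. Convexity only allows $N_f+2|\kappa|\leq 2n$.

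For classical groups of rank at most 8, part (3) and the ``only if'' in part (1) still hold. Our sufficient conditions leave finitely many triples $(G,\bfN,\kappa)$ undecided there, up to trivial summands of $\bfN$. We also do not treat half-hypermultiplets.

The trichotomy in Theorem~\ref{ith:1}, and through it the existence statements in Theorem~\ref{ith:2}, depend on the existence of good minimal models for klt pairs. This was established in preprints of 2026 \cite{OAI,HW,LA}, and we state what we need as Theorem~\ref{thm:GMM}. Finite generation, the necessary conditions, the construction of non-constant functions and Theorem~\ref{thm:convex} do not use it.

There is related work in several directions. The hyperk\"ahler metrics on these moduli spaces are studied in \cite{HV,ABL}, and the rank-1 picture is familiar from \cite{GMS}. Elliptic Coulomb branches of certain quivers appear in \cite{FMP,AH}. Filtrations by line bundles on powers of $E$ are central to Rains's elliptic double affine Hecke algebras \cite{Rai}. Marginal theories are known to give elliptic difference operators, among them those of Ruijsenaars, of van Diejen and of \cite{NNR}.

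Section~\ref{sec:branch} defines $\M$ and records its local structure. Section~\ref{sec:trichotomy} proves Theorem~\ref{ith:1}. Section~\ref{sec:prepotential} relates the three cases to the prepotential, and Section~\ref{sec:classification} proves Theorem~\ref{ith:2}.

\section{The elliptic Coulomb branch}\label{sec:branch}

\subsection{Setup and notation}

\subsubsection{The base}
We work over $\C$. Let $T\subset G$ be a maximal torus with Weyl group $W$ and cocharacter lattice $\Lambda$, and let $Q\subset\Lambda$ be the coroot lattice. Fix an invariant inner product $(\,,)$ on $\LT_\R$. We write $e^\lambda$ for the character of $T^\vee=\Spec\C[\Lambda]$ attached to $\lambda\in\Lambda$. Put
\[A=E\otimes_\Z Q,\qquad p\colon A\to B=A/W.\]
By Looijenga's theorem \cite{Loo}, $B$ is a weighted projective space, one of whose weights is $1$. In particular, $H^i(B,\cO_B)=0$ for $i>0$.

A non-zero weight $\chi$ defines a homomorphism $A\to E$. For $m\in E$, let $D_{\chi,m}$ be the divisor $\chi(a)+m=0$, and for a root $\alpha$, let $D_\alpha=D_{\alpha,0}$. Coroots are primitive in $Q$, so $D_\alpha$ is the fixed locus of the reflection $s_\alpha$.

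We record the first Chern class of a divisor $\sum n_iD_{\chi_i,m_i}$ by the quadratic form $\sum n_i\chi_i^2$ on $\LT_\R$. The divisor is ample if and only if this form is positive definite. If its line bundle has a non-zero section, then the form is positive semi-definite.

\subsubsection{Masses and twists}
Choose a decomposition $\bfN=\bigoplus\bfN_j$ and a {\bf mass} $m_j\in E$ for each summand. A sum over $(\chi,m)\in\bfN$ runs over the non-zero weights, with multiplicity, each paired with the mass of its summand.

We also fix a non-trivial representation $\bfV$ of $G$. When $G$ is simply connected, we take one of smallest dimension. A {\bf twist} is a divisor $\bk=\sum k_q[q]$ on $E$ supported at non-torsion points. With $x_+=\max(x,0)$, define for $\lambda\in\Lambda$
\begin{equation}\label{eq:Theta}
\Theta_\lambda=\sum_{(\chi,m)\in\bfN}\chi(\lambda)_+D_{\chi,m}+\sum_{q}\sum_{\chi\in\bfV}k_q\,\chi(\lambda)D_{\chi,q}-\sum_\alpha\alpha(\lambda)_+D_\alpha,
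\end{equation}
and let $L_\lambda=\cO_A(-\Theta_\lambda)$. The class of $L_\lambda$ is the quadratic form
\begin{equation}\label{eq:tau}
\tau_\lambda=\sum_\alpha\alpha(\lambda)_+\alpha^2-\sum_{\chi\in\bfN}\chi(\lambda)_+\chi^2-\deg\bk\sum_{\chi\in\bfV}\chi(\lambda)\chi^2 .
\end{equation}
This formula makes sense for all $\lambda\in\LT_\R$. It is the Hessian at $\lambda$ of the $W$-invariant $C^2$ function
\[6\cF(\phi)=\sum_\alpha\alpha(\phi)_+^3-\sum_{\chi\in\bfN}\chi(\phi)_+^3-\deg\bk\sum_{\chi\in\bfV}\chi(\phi)^3 .\]
Since $2x_+^3=|x|^3+x^3$, this is the prepotential \eqref{eq:IMS}. For $SL(n)$ with $n\geq 3$, varying $\deg\bk$ moves $\kappa$ through a coset of $\Z$. This extends the remark on Chern--Simons levels in \cite[\S2.2.5]{Web}. Adding a divisor of degree $0$ to $\bk$ does not affect $\cF$, and we call this {\bf changing the coupling}.

\subsection{Construction}
Let $Z\subset A$ be a prime divisor, with local ring $\cO_Z$ and uniformizer $t$. Let $n_Z(\lambda)$ be the coefficient of $Z$ in $\Theta_\lambda$.

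If $Z$ lies in no $D_\alpha$, then $n_Z$ is the maximum of two linear functions. If $Z\subset D_\alpha$, then the twist does not contribute, and the weights that do contribute come in opposite pairs exchanged by $s_\alpha$. Thus $n_Z(\lambda)=(c_Z-1)|\alpha(\lambda)|$ for some $c_Z\in\frac12\Z_{\geq0}$. Define a normal subring of $\C(A)[\Lambda]$ by
\begin{equation}\label{eq:RZ}
R_Z=\begin{cases}
\cO_Z[\Lambda]\big[(e^{\alpha^\vee}-1)/t\big] & \text{if } Z\subset D_\alpha\text{ and }c_Z=0,\\[2pt]
\cO_Z[\Lambda]\big[(e^{2\alpha^\vee}-1)/t\big] & \text{if } Z\subset D_\alpha\text{ and }c_Z=\tfrac12,\\[2pt]
\bigoplus_\lambda t^{n_Z(\lambda)}\cO_Z\,e^\lambda & \text{otherwise.}
\end{cases}
\end{equation}

\begin{Definition}
For $U\subset B$ open, let $\sA(U)$ be the ring of $W$-invariant elements $f=\sum f_\lambda e^\lambda$ of $\C(A)[\Lambda]$ which lie in $R_Z$ for every $Z$ meeting $p^{-1}(U)$. The {\bf elliptic Coulomb branch} is the relative spectrum $\varrho\colon\M=\Spec_B\sA\to B$.
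\end{Definition}

The invariants of the rings \eqref{eq:RZ} are the abelian and rank-1 Coulomb branch algebras of \cite[\S2.2, \S2.3.2]{Web}. For $\bk=0$, we thus recover Webster's construction, with the base of the simply connected cover and with the flavor parameters set equal to the masses.

The function field of $\M$ is $\C(A\times T^\vee)^W$. It carries the 2-form
\[\omega=\sum_i da^i\wedge\dlog e^{\lambda_i},\]
where $\lambda_i$ is a basis of $\Lambda$ and $da^i$ is the dual basis of invariant 1-forms on $A$. Up to an overall sign, the Poisson bracket with $u\in\C(B)$ is
\begin{equation}\label{eq:bracket}
\{u,f\}=\sum_\lambda(\partial_\lambda u)f_\lambda e^\lambda .
\end{equation}

\begin{Remark}\label{rem:isogeny}
The rings $R_Z$ are graded by $\Lambda/Q$. Suppose that $\bfN$ and $\bfV$ factor through a quotient of $G$. Then $\C[\M]$ is the ring of invariants of a finite group acting on the corresponding ring for the quotient. In particular, the two rings have the same transcendence degree.
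\end{Remark}

\subsection{Local structure}

The {\bf support} of $f=\sum f_\lambda e^\lambda$ is the set of $\lambda$ with $f_\lambda\neq0$. Call a $W$-invariant set $\Omega\subset\Lambda$ {\bf saturated} if its dominant elements form a lower set for the dominance order. Let $\sA_\Omega\subset\sA$ be the subsheaf of sections supported in $\Omega$. If $P$ is a $W$-invariant convex set, then $P\cap\Lambda$ is saturated, and we write $\sA_P$ for the corresponding sheaf. For dominant $\lambda$ with stabilizer $W_\lambda$, put
\[\sG_\lambda=(p_*L_\lambda)^{W_\lambda}.\]

We also fix a linear form on $\LT_\R$ which is positive on simple coroots and injective on $\Lambda$. The point of the support of $f\neq0$ where this form is largest is the {\bf leading exponent} of $f$. It is dominant, and leading terms are multiplicative.

We use three facts about the rational Coulomb branch algebra of a connected reductive group, embedded in $\C(\LT)[\Lambda]^W$ by localization. They are contained in \cite[Th.~5.26, \S6(i), Lem.~6.9, Prop.~6.15]{BFN}. See also \cite[\S2.4.1]{Web}, whose sign conventions we follow.
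\begin{enumerate}[label=(\roman*)]
\item The algebra is cut out by the conditions \eqref{eq:RZ}, with root and weight hyperplanes in place of our divisors.
\item It has a basis of dressed monopole operators indexed by dominant coweights. Those of coweight $\lambda$ are supported in the smallest saturated set containing $\lambda$. Their coefficients of $e^\lambda$ form a basis of $\C[\LT]^{W_\lambda}\prod\chi^{\chi(\lambda)_+}/\prod\alpha^{\alpha(\lambda)_+}$.
\item The form $\omega$ is symplectic on the smooth locus of its spectrum.
\end{enumerate}

\begin{Proposition}\label{prop:local}\hfill
\begin{enumerate}
\item Let $\Omega$ be finite and saturated, and let $\lambda$ be a maximal dominant element of $\Omega$. The coefficient of $e^\lambda$ gives an exact sequence
\[0\to\sA_{\Omega\setminus W\lambda}\to\sA_\Omega\to\sG_\lambda\to0 .\]
In particular, $\sA_{\{0\}}=\cO_B$.
\item Let $P$ be a $W$-invariant lattice polytope with $0$ in its interior. Then $\bigoplus_{d\geq0}\sA_{dP}\,s^d$ is a finitely generated $\cO_B$-algebra. In particular, $\M$ is a normal variety.
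\item Every prime divisor of $\M$ dominates $B$ or a divisor of $B$, and $\omega$ is symplectic on the smooth locus of $\M$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) The elements of the rings $R_Z$ supported in $\Omega$ are the stalks in codimension 1 of a coherent reflexive sheaf on $A$. The sheaf $\sA_\Omega$ is the invariant part of its pushforward. We check exactness after completing at a point $b\in A$.

Let $G_b\subset G$ be the connected reductive subgroup with maximal torus $T$ and roots $\{\alpha\mid\alpha(b)=0\}$. Let $\bfN_b$ be the sum of the weight spaces with $\chi(b)+m=0$, which is a representation of $G_b$. As in \cite[\S2.4.2]{Web}, the exponential map identifies the formal neighborhood of $b$ with that of $0\in\LT$. This identification is equivariant for the stabilizer $W_b$, and it turns our divisors into hyperplanes.

We remove the twist by multiplying $e^\lambda$ by $\prod\chi^{k_q\chi(\lambda)}$, the product being over the divisors $D_{\chi,q}$ of the twist which pass through $b$. This substitution is $W_b$-equivariant and preserves $\omega$. Along a root hyperplane of $G_b$ its factors are units, because $q$ is not torsion. For $\lambda=\alpha^\vee$, the product equals $1$ on the hyperplane $\alpha=0$, because the factors for $\chi$ and $s_\alpha\chi$ cancel. So the substitution preserves $R_Z$ for root divisors $Z$.

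By (i), the completion of $\sA_\Omega$ is therefore obtained from the corresponding part of the completed rational Coulomb branch algebra of $(G_b,\bfN_b)$ by taking invariants of $W_b/W(G_b)$. The set $\Omega$ is saturated for $G_b$. Every $G_b$-dominant element of $W\lambda$ is maximal in $\Omega$ for the dominance order of $G_b$, since all elements of $W\lambda$ have the same length and $\lambda$ is maximal for $G$. So (ii) gives the exact sequence before taking invariants, and taking invariants is exact.

(2) By (1), the algebra of leading terms is $S=\bigoplus\sG_\lambda s^d$, where the sum is over $d\geq0$ and dominant $\lambda\in dP$. It lies in $\tilde S=\bigoplus(p_*L_\lambda)s^d$. The algebra $\tilde S$ is finitely generated, because $\Theta_\lambda$ is linear on each of finitely many rational cones covering the dominant chamber. It is integral over $S$, because a section $g$ of $p_*L_\lambda$ is a root of $\prod_{w\in W_\lambda}(x-wg)$. By the Artin--Tate lemma, $S$ is finitely generated, and lifts of its generators generate $\bigoplus\sA_{dP}s^d$. Setting $s=1$ shows that $\sA$ is finitely generated. It is normal because the rings $R_Z$ are.

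(3) Removing a subset of codimension $2$ from $B$ does not change the sections of $\sA$. Removing a divisor from a normal affine variety always enlarges its ring of functions. This proves the first claim. The second can now be checked over a general point $b$ of a divisor in $A$. There $W_b=W(G_b)$, so it follows from (iii) and the comparison above.
\end{proof}

Since $\M$ is normal, the Poisson bracket preserves $\sA$.

\section{The trichotomy}\label{sec:trichotomy}

The proof of Theorem~\ref{ith:1} has two parts. We first use a global function to construct a proper model of the map $\M\to Y$. We then restrict the possible fibers, using the fact that $\M$ has only one logarithmic 2-form up to scalars.

\subsection{Logarithmic forms}

We call a rational differential form {\bf logarithmic} if it has at worst a logarithmic pole along every divisorial valuation. Equivalently, it is a section of $\Omega^\bullet(\log\partial)$ on any smooth projective model whose normal crossing boundary $\partial$ contains its poles. Such forms are preserved by pullback, and by restriction to subvarieties not contained in $\partial$.

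A finite extension of discrete valuation rings in characteristic $0$ is log \'etale. So a form is logarithmic if its pullback to a finite extension is, and traces of logarithmic forms are logarithmic.

For a divisorial valuation $v$ of $\C(\M)$, let $a(v)=1+\ord_v(\omega^r)$. For a non-zero rational linear form $\xi$ on $\LT_\R$, define a valuation by
\[v_\xi(f)=\min\{\xi(\lambda)\mid f_\lambda\neq0\}.\]
We call these valuations {\bf monomial}.

\begin{Lemma}\label{lem:discrepancy}
The form $\omega$ is logarithmic. We have $a(v)\geq0$, with equality exactly for the monomial valuations. A smooth projective model of $\M$ has no non-zero holomorphic $2$-forms.
\end{Lemma}

\begin{proof}
Let $\overline{T^\vee}$ be a smooth projective toric compactification of $T^\vee$. On $A\times\overline{T^\vee}$, the form $\omega$ is a non-degenerate logarithmic form. The divisors of log discrepancy $0$ over this normal crossing pair are exactly the toric ones. Under a finite extension, $a(v)$ is multiplied by the ramification index, so the first two claims descend to $\C(\M)$.

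A holomorphic 2-form on a projective model of $\M$ pulls back to a $W$-invariant holomorphic 2-form on $A\times\overline{T^\vee}$. The space of these is $(\bigwedge^2\LT^*)^W=0$.
\end{proof}

\begin{Lemma}\label{lem:unique}
A logarithmic $2$-form which is regular on the smooth locus of $\M$ is a constant multiple of $\omega$.
\end{Lemma}

\begin{proof}
Let $\sigma$ be the pullback of such a form to $A\times T^\vee$. Each $\Spec R_Z$ is a localization of a finite normal cover of $\M$, so $\sigma$ is regular on it in codimension 1. In particular, $\sigma$ is regular on $A^\circ\times T^\vee$ for a dense open $A^\circ\subset A$. The logarithmic cotangent bundle of $\overline{T^\vee}$ is trivial, so
\[\sigma=\sigma_2+\sum_i\beta_i\wedge\dlog e^{\lambda_i}+\sigma_0 .\]
Here $\lambda_i\in\Lambda$ is any basis of $\LT$, the term $\sigma_2\in\bigwedge^2\LT$ has constant coefficients, and $\beta_i,\sigma_0$ are logarithmic forms on $A$. Each of the three terms is $W$-invariant, so $\sigma_2=0$. We claim that $\beta=\sum\beta_i\otimes\lambda_i$ is regular along every prime divisor $Z\subset A$.

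Suppose that $R_Z$ is given by the last line of \eqref{eq:RZ}, and let $\ell$ be one of the linear pieces of $n_Z$. The functions $z^\lambda=t^{\ell(\lambda)}e^\lambda$ identify an open subset of $\Spec R_Z$ with $\Spec\cO_Z\times T^\vee$. In these coordinates, $\sigma$ is the sum of $\sum\beta_i\wedge\dlog z^{\lambda_i}$ and a form pulled back from $A$. Hence each $\beta_i$ is regular along $Z$.

In the other two cases, take $\lambda_1=\alpha^\vee$ and $\lambda_2,\dots,\lambda_r\in\ker\alpha$. The residue of $\beta$ along $Z$ is fixed by $s_\alpha$, so $\beta_1$ is regular along $Z$. Consider the divisor $t=0$, $e^{\alpha^\vee}=1$ in $\Spec R_Z$. Along it, the map to $\Spec\cO_Z$ is smooth, with relative \'etale coordinates $(e^{\alpha^\vee}-1)/t$ and $e^{\lambda_2},\dots,e^{\lambda_r}$. The term $\beta_1\wedge\dlog e^{\lambda_1}$ is regular there. So the remaining $\beta_i$ are regular as well, which proves the claim.

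Thus $\beta\in(\LT^*\otimes\LT)^W$, which is one-dimensional. After subtracting a multiple of $\omega$, we may assume that $\sigma=\sigma_0$. The same charts show that $\sigma_0$ is regular along every $Z$, and so $\sigma_0\in(\bigwedge^2\LT^*)^W=0$.
\end{proof}

\subsection{Compactification}

Suppose that $f\in\C[\M]$ is not constant, and let $P$ be the convex hull of its support. We have $P\neq\{0\}$, because $B$ is projective. Since $W$ acts irreducibly, $P$ contains $0$ in its interior. In the spirit of the polytopal compactifications of \cite{GHKK}, put
\[\Mbar=\Proj_B\bigoplus_{d\geq0}\sA_{dP}\,s^d .\]
This is a projective variety by Proposition~\ref{prop:local}. The elements $s$ and $fs$ cut out effective $\Q$-Cartier $\Q$-divisors $D_\infty$ and $D_0$. We have $D_0-D_\infty=\dv(f)$, and the complement of $D_\infty$ is $\M$. Let $D$ be the reduced support of $D_\infty$.

\begin{Proposition}\label{prop:klt}
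The variety $\Mbar$ is normal, the pair $(\Mbar,D)$ is log canonical, and $K_{\Mbar}+D\sim0$. For small rational $\epsilon>0$, the divisor $\Delta=D-\epsilon D_\infty+2\epsilon D_0$ is effective, the pair $(\Mbar,\Delta)$ is klt, and
\[K_{\Mbar}+\Delta\sim_\Q\epsilon D_\infty .\]
\end{Proposition}

\begin{proof}
Write $P=\{\xi_i\geq-1\text{ for all }i\}$ for finitely many rational linear forms $\xi_i$. Our graded algebra is the subring of $\sA[s^{\pm1}]$ on which the valuations $gs^d\mapsto v_{\xi_i}(g)+d$ are non-negative. So it is normal, and every height one prime containing $s$ comes from one of these valuations. Hence the components of $D$ are monomial. By Lemma~\ref{lem:discrepancy} and Proposition~\ref{prop:local}(3), we have $\dv(\omega^r)=-D$. The log discrepancy of $v$ for the pair $(\Mbar,D)$ is therefore $a(v)\geq 0$.

Now let $v=v_\xi$ be any monomial valuation. For sufficiently divisible $d$, the line bundle $\cO(d)$ is generated at the center of $v$ by some $gs^d$ with $g$ supported in $dP$. Thus
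\[v(D_\infty)=-v(g)/d\leq-\min_P\xi=-v(f).\]
Since $v(D_0)=v(D_\infty)+v(f)$ is non-negative, we conclude that $v(D_0)=0$ and $v(D_\infty)=-\min_P\xi>0$.

Take a log resolution of $(\Mbar,D+D_0)$. The log discrepancy for $\Delta$ of a divisor $v$ on it is $a(v)+\epsilon v(D_\infty)-2\epsilon v(D_0)$. If $a(v)=0$, this is positive by the previous paragraph. For the finitely many other relevant divisors, it is positive once $\epsilon$ is small. The remaining claims are clear.
\end{proof}

\begin{Corollary}\label{cor:fg}
The ring $\C[\M]$ is finitely generated.
\end{Corollary}

\begin{proof}
We may assume that it contains a non-constant function. The log canonical ring of a projective klt pair is finitely generated \cite[Cor.~1.1.2]{BCHM}. By Proposition~\ref{prop:klt}, the section ring of a multiple of $D_\infty$ is therefore finitely generated, and $\C[\M]$ is a quotient of this ring.
\end{proof}

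\begin{Example}
Let $G=SL(2)$ with $N_f$ doublets, and form $\Mbar$ using $P=[-\alpha^\vee,\alpha^\vee]$. It is a rational surface. The anticanonical curve $D$ is a copy of $A=E$, with normal bundle $L_{\alpha^\vee}$ of degree $8-N_f$. For $N_f\leq7$ we obtain a weak del Pezzo surface, possibly with Du Val singularities. For $N_f=8$ and torsion normal bundle, we obtain an elliptic surface. In all other cases $\C[\M]=\C$. Theorem~\ref{ith:1} says that nothing intermediate happens in higher rank.
\end{Example}

\subsection{A proper model}

The following is the existence of good minimal models, in the form that we need. It follows from the minimal model and abundance theorems of \cite{OAI}; see \cite[Cor.~1.2]{HW} and also \cite{LA}. One applies these results to a small $\Q$-factorialization.

\begin{Theorem}\label{thm:GMM}
Let $(X,\Delta)$ be a projective klt pair with rational boundary, such that $K_X+\Delta$ is $\Q$-linearly equivalent to an effective divisor. Then there is a birational map $\varphi\colon X\dashrightarrow X'$ to a normal projective variety such that:
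\begin{enumerate}
\item $\varphi^{-1}$ contracts no divisor, and every divisor contracted by $\varphi$ lies in the stable base locus of $K_X+\Delta$;
\item $(X',\varphi_*\Delta)$ is klt and $K_{X'}+\varphi_*\Delta$ is semiample.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{thm:trichotomy}
Suppose that $Y=\Spec\C[\M]$ is not a point. Then $\M$ is isomorphic in codimension $1$ to a variety $\M'$ with symplectic singularities, for which $g\colon\M'\to Y$ is projective with connected fibers. Exactly one of the following holds.
\begin{enumerate}
\item The ring $\C[\M]$ is Poisson commutative of dimension $r$. The general fiber of $g$ is a Lagrangian abelian variety contained in the smooth locus of $\M'$.
\item The map $g$ is birational, and $Y$ has symplectic singularities.
\end{enumerate}
\end{Theorem}

\begin{proof}
{\bf The model.} Apply Theorem~\ref{thm:GMM} to $(\Mbar,\Delta)$. The divisor $\varphi_*D_\infty$ is semiample and effective. So it is the pullback of an effective ample $\Q$-divisor under a morphism with connected fibers. Its complement $\M'$ is thus projective over an affine variety.

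The stable base locus of $D_\infty$ does not meet $\M$, so $\M$ and $\M'$ are isomorphic in codimension $1$. They have the same global functions, and the affine variety is therefore $Y$. The form $\omega$ is symplectic on the smooth locus of $\M'$. Since $K_{\M'}$ is trivial and $\M'$ underlies a klt pair, it has canonical singularities. These are symplectic singularities by \cite{Nam}.

Choose a projective resolution $U\to\M'$ and a smooth projective compactification $\overline U$ with normal crossing boundary. The form $\omega$ is regular on $U$ and logarithmic on $\overline U$. We also write $g$ for the map $U\to Y$. Let $U_y$ be its general fiber, and let $\delta=\dim U_y$.

{\bf The fibers are isotropic.} Since $\omega$ is closed, the class of $\omega|_{U_y}$ is invariant under monodromy. By the theorem of the fixed part \cite[Th.~4.1.1]{Del}, it lies in the image of the morphism of Hodge structures $H^2(\overline U)\to H^2(U_y)$. The class has type $(2,0)$, and $H^{2,0}(\overline U)=0$ by Lemma~\ref{lem:discrepancy}. Hence $\omega|_{U_y}=0$, and in particular $\delta\leq r$.

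If $\delta=0$, then $g$ is birational and $U$ is a resolution of $Y$. Every prime divisor of $Y$ is a divisor of $\M'$, so $\omega$ is symplectic on the smooth locus of $Y$. This is case (2). From now on, assume that $\delta>0$.

{\bf The functions commute.} Intersecting $U$ with $\delta$ general hyperplanes gives a smooth subvariety $S$, which is proper and generically finite over $Y$, say of degree $n$. Let $\sigma$ be the trace of $\omega|_S$ down to $Y$. This is a logarithmic form, and so $g^*\sigma$ is logarithmic.

We claim that $g^*\sigma$ is regular on $U$. Let $\Gamma$ be a resolution of the union of those components of $U\times_YS$ which dominate $U$. The projection $\Gamma\to U$ is proper and generically finite, and $g^*\sigma$ is the trace along it of the pullback of $\omega|_S$. The trace of a regular form along a proper generically finite map of smooth varieties is regular, which proves the claim.

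By Lemma~\ref{lem:unique}, $g^*\sigma$ is a multiple of $\omega$. It is degenerate, because $\delta>0$. Hence $\sigma=0$.

Now let $h,h'\in\C[\M]$, with Hamiltonian vector fields $\eta,\eta'$. These descend to vector fields on $Y$. Let $y$ be general, and let $x\in S$ lie over $y$. Let $w,w'\in T_xS$ be the vectors with the same images in $T_yY$ as $\eta(x),\eta'(x)$. The differences $w-\eta(x)$ and $w'-\eta'(x)$ lie in $T_xU_y$. This subspace is isotropic, and it is orthogonal to $\eta(x)$ and $\eta'(x)$. Therefore
\[\omega(w,w')=\omega(\eta,\eta')(x)=\pm\{h,h'\}(y),\]
with a sign depending only on conventions. Summing over $x$ gives $0=\sigma(\eta,\eta')=\pm n\{h,h'\}$. Thus $\C[\M]$ is Poisson commutative, so $\dim Y\leq r$. Together with $\delta\leq r$, this shows that $\delta=\dim Y=r$.

{\bf The fibers are abelian varieties.} The general fiber $\M'_y$ is projective, with canonical singularities and trivial canonical class, so it is not uniruled. Hence $\operatorname{Aut}^0(\M'_y)$ has no non-trivial connected linear subgroup, and it is an abelian variety. The Hamiltonian vector fields of local coordinates at $y$ are tangent to $\M'_y$ and span its tangent space at a general point. So this abelian variety has a dense orbit, which must be all of $\M'_y$. In particular, $\M'_y$ is smooth. Since $g$ is flat over the smooth point $y$, the variety $\M'$ is smooth along $\M'_y$.
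\end{proof}

\section{The prepotential}\label{sec:prepotential}

We now look for ways to decide which case occurs. Necessary conditions come from the leading term of a global function. Sufficient conditions come from lifting theta functions at the bottom of the filtration.

\subsection{Necessary conditions}

The following implication is among those conjectured in \cite[\S3.2]{JKVZ}.

\begin{Lemma}\label{lem:positivity}
Let $\lambda\neq0$ be dominant. If $\tau_\lambda\geq0$, then $\cF\geq0$. If $\tau_\lambda$ is positive definite, then $\cF>0$ away from $0$.
\end{Lemma}

\begin{proof}
For dominant $\phi$, we have $2\partial_\lambda\cF(\phi)\geq\tau_\lambda(\phi)$. Indeed, the root terms and the twist terms on the two sides agree, and $\chi(\phi)_+^2\chi(\lambda)\leq\chi(\phi)^2\chi(\lambda)_+$.

Let $\phi$ be a dominant point where $\cF$ attains its minimum on the unit sphere. The gradient of $\cF$ there is $3\cF(\phi)\phi$, so $6\cF(\phi)(\phi,\lambda)\geq\tau_\lambda(\phi)$. Finally, $(\phi,\lambda)>0$, because the root system is irreducible.
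\end{proof}

\begin{Proposition}\label{prop:necessary}
If $\C[\M]\neq\C$, then $\cF\geq0$. If $\M\to Y$ is birational, then $\cF>0$ away from $0$.
\end{Proposition}

\begin{proof}
A non-constant function has a leading exponent $\lambda\neq0$. By Proposition~\ref{prop:local}(1), its leading coefficient is a non-zero section of $L_\lambda$. So $\tau_\lambda\geq0$.

If $\M\to Y$ is birational, write a non-constant $u\in\C(B)$ as $f/f'$ with $f,f'\in\C[\M]$. These have the same leading exponent $\lambda$, and $u=f_\lambda/f'_\lambda$. So the zero divisor of the section $f'_\lambda$ of $L_\lambda$ contains the polar divisor of $u$ on $A$. The latter is the pullback of an ample divisor on $B$, and hence $\tau_\lambda$ is positive definite. In both cases, Lemma~\ref{lem:positivity} applies.
\end{proof}

\subsection{Theta functions}

Let $\fz_\lambda\subset\LT_\R$ be the fixed space of $W_\lambda$.

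\begin{Lemma}\label{lem:theta}
Let $\lambda\in\Lambda$ be dominant and non-zero, with $\tau_\lambda\geq0$.
\begin{enumerate}
\item If $\tau_\lambda$ is definite on $\fz_\lambda$, then $L_\lambda$ is semiample, $H^0(\sG_\lambda)\neq0$, and $H^i(\sG_\lambda)=0$ for $i>0$.
\item If the kernel of $\tau_\lambda$ on $\fz_\lambda$ is a line not orthogonal to $\lambda$, then $H^0(\sG_\lambda)\neq0$ after a suitable change of coupling.
\end{enumerate}
\end{Lemma}

\begin{proof}
Call a $W_\lambda$-equivariant line bundle {\it even} if each reflection acts trivially on the fibers over its fixed divisor. A line bundle has at most one even structure, since $W_\lambda$ is generated by reflections. The bundle $L_\lambda$ is even, because $\Theta_\lambda$ contains no component of $D_\alpha$ when $\alpha(\lambda)=0$.

Let $A'\subset A$ be the abelian subvariety spanned by the coroots orthogonal to $\lambda$, and let $A''=E\otimes(Q\cap\fz_\lambda)$. The map $\iota\colon A''\to A/A'$ is an isogeny, and the base change of $\pi\colon A\to A/A'$ along $\iota$ is $A'\times A''$. Since $\tau_\lambda$ is $W_\lambda$-invariant, it has no cross terms between the two factors. Thus $L_\lambda$ pulls back to $L'\boxtimes L''$, where $L'=L_\lambda|_{A'}$ and $W_\lambda$ acts trivially on $L''$.

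By Looijenga's theorem, $A'/W_\lambda$ is a product of weighted projective spaces. Its class group is generated by a hyperplane of weight $1$ in each factor. Being even, $L'$ descends to this quotient away from codimension $2$. So $L'=\cO(\sum d_jH_j)$ equivariantly, where the $H_j$ are the pullbacks of these hyperplanes. We have $d_j\geq0$, because $\tau_\lambda\geq0$. Each factor of $L'$ is therefore either ample or trivial. It follows that $L'$ is semiample, that $H^0(A',L')^{W_\lambda}\neq0$, and that $H^i(A',L')^{W_\lambda}=0$ for $i>0$.

Let $\sE=(\pi_*L_\lambda)^{W_\lambda}$. We have shown that
\[H^i(\sG_\lambda)=H^i(A/A',\sE),\qquad \iota^*\sE\cong(L'')^{\oplus n}\quad\text{for some }n>0.\]

In case (1), $L''$ is ample, so $L_\lambda$ is semiample. The bundle $\sE$ is a summand of $\iota_*\iota^*\sE$, so it has no higher cohomology. Its Euler characteristic is $n\,h^0(L'')/\deg\iota>0$.

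In case (2), let $C\subset A''$ be the elliptic curve corresponding to the kernel. Let $\Sigma\subset\Pic^0(A/A')$ be the closed set of $\zeta$ with $H^0(\sE\otimes\zeta)\neq0$. By the projection formula, $\Sigma+\ker\iota^*$ is the set of $\zeta$ for which $L''\otimes\iota^*\zeta$ has a section. This happens exactly when that bundle is trivial on $C$ \cite[\S3.3]{BL}. Since $\ker\iota^*$ is finite, $\Sigma$ contains a coset of the connected kernel $K$ of $\Pic^0(A/A')\to\Pic^0(C)$.

Put $\lambda^\flat=\sum_{\chi\in\bfV}\chi(\lambda)\chi$. This is a positive multiple of $(\lambda,\cdot)$, and it defines a map $A/A'\to E$. Adding $[q]-[q']$ to $\bk$ tensors $L_\lambda$ with the pullback under $\lambda^\flat$ of a line bundle of degree $0$ on $E$, and every such bundle arises. This identification is equivariant, because both sides are even. So changing the coupling lets us tensor $\sE$ with any element of $(\lambda^\flat)^*\Pic^0(E)$. By hypothesis, $\lambda^\flat$ is non-constant on $C$, so this subgroup meets every coset of $K$.
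\end{proof}

\subsection{Sufficient conditions}

The next result rules out the integrable case without requiring us to find two functions that fail to commute.

\begin{Proposition}\label{prop:H1}
Let $\Omega$ be finite and saturated. If $\sA_\Omega$ has a non-constant global section and $H^1(B,\sA_\Omega)=0$, then $\M$ is superconformal.
\end{Proposition}

\begin{proof}
Let $f$ be such a section, with Hamiltonian vector field $\eta$. Let $H$ be an effective very ample divisor on $B$, with local equations $h_i$ on an affine cover. By \eqref{eq:bracket}, the functions $\eta(\log(h_i/h_j))$ form a cocycle with values in $\sA_\Omega$. By hypothesis, it is the coboundary of a cochain $(b_i)$. Thus the expressions $\eta(\log h_i)-b_i$ glue to a rational function $\psi$ on $\M$.

Suppose that we are in case (1) of Theorem~\ref{thm:trichotomy}. Let $H'$ be the divisor on $\M'$ corresponding to $\varrho^*H$. For any local equation $h'$ of $H'$ on the smooth locus, the function $\eta(\log h')-\psi$ has no polar divisor, so it is regular.

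Restrict to a general fiber $\M'_y$, on which $\eta$ is a translation-invariant vector field, and put $L=\cO(H')|_{\M'_y}$. The regular functions just found show that the contraction of $\eta$ with $c_1(L)\in H^1(\Omega^1)$ vanishes in $H^1(\M'_y,\cO)$. So $\eta$ is tangent to the connected kernel of the homomorphism $\M'_y\to\Pic^0(\M'_y)$ defined by $L$. Every section of $L$ is pulled back from the quotient by this kernel \cite[\S3.3]{BL}. Hence $\eta$ kills all ratios of sections of $L$.

The ratios of sections of $\cO_B(H)$ generate $\C(B)$, so $\{u,f\}=0$ for all $u\in\C(B)$. By \eqref{eq:bracket}, this forces $f_\lambda=0$ for all $\lambda\neq0$. Then $f$ is constant, which is a contradiction.
\end{proof}

Let $\theta$ be the coroot of the highest root. The only dominant coweight strictly below $\theta$ is $0$.

\begin{Corollary}\label{cor:sufficient}
Let $\lambda\in\Lambda$ be $\theta$ or a non-zero dominant minuscule coweight.
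\begin{enumerate}
\item If $H^0(\sG_\lambda)\neq0$, then $\M$ is not trivial.
\item If $\tau_\lambda\geq0$ and $\tau_\lambda$ is definite on $\fz_\lambda$, then $\M$ is superconformal.
\end{enumerate}
\end{Corollary}

\begin{proof}
The set $\Omega=W\lambda\cup\{0\}$ is saturated, and we have an exact sequence
\[0\to\cO_B\to\sA_\Omega\to\sG_\lambda\to0.\]
Since $H^1(\cO_B)=0$, sections of $\sG_\lambda$ lift to $\sA_\Omega$, and $H^1(\sA_\Omega)$ embeds in $H^1(\sG_\lambda)$. This proves (1). Part (2) follows from Lemma~\ref{lem:theta}(1) and Proposition~\ref{prop:H1}.
\end{proof}

\subsection{Convex prepotentials}

In the range considered in \cite{IMS}, we can say more, and Theorem~\ref{thm:GMM} is not needed.

\begin{Theorem}\label{thm:convex}
Suppose that $\cF$ is convex and not identically zero. Then $\M\to Y$ is proper and birational, and $H^i(\M,\cO)=0$ for $i>0$. Taking leading terms gives an isomorphism
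\[\operatorname{gr}\C[\M]\cong\bigoplus_{\lambda\text{ dominant}}H^0(A,L_\lambda)^{W_\lambda}.\]
\end{Theorem}

\begin{proof}
Convexity gives $\tau_\phi\geq0$ for all $\phi$, and hence $\cF\geq 0$. If $\cF$ vanished at some $\phi\neq0$, it would vanish on the convex hull of $W\phi$, and so everywhere. Thus $\cF>0$ away from $0$.

We claim that $\tau_\lambda$ is definite on $\fz_\lambda$ for each dominant $\lambda\neq0$. Suppose that $\tau_\lambda(v)=0$ for some $v\in\fz_\lambda$. The function $\phi\mapsto\tau_\phi(v)$ is concave and non-negative on the dominant chamber. So it vanishes on the whole face which has $\lambda$ in its relative interior. For $\phi$ in this face, $v$ lies in the kernel of $\tau_\phi$, and Euler's identity gives $\partial_v\cF(\phi)=0$.

At a fundamental coweight $\varpi$, the gradient of $\cF$ is fixed by $W_\varpi$, so it is a positive multiple of $\varpi$. Therefore $v$ is orthogonal to the fundamental coweights in the face. These span $\fz_\lambda$, so $v=0$.

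Lemma~\ref{lem:theta}(1) now shows that no $\sG_\lambda$ has higher cohomology. With Proposition~\ref{prop:local}(1), this gives the vanishing and the formula for $\operatorname{gr}\C[\M]$.

Cover the dominant chamber by finitely many rational cones on which $\Theta_\lambda$ is linear. On each ray, choose a lattice point $\lambda$ and $W_\lambda$-invariant sections which generate $L_\lambda$. This is possible by semiampleness, after taking norms. The algebra $\bigoplus p_*L_\lambda$ is finite over the $\cO_B$-algebra that these sections generate, and hence so is $\bigoplus\sG_\lambda$. Lift the sections to functions $f_1,\dots,f_l\in\C[\M]$. Then $\sA$ is finite over $\cO_B[f_1,\dots,f_l]$, so $\M\to B\times\mathbb A^l$ is finite. Therefore $\M\to Y$ is proper, and it has connected fibers.

Finally, $L_\lambda$ is ample and $W_\lambda$ is trivial for all regular $\lambda$. So the leading terms generate a field of transcendence degree $2r$. Hence $\dim Y=2r$, and $\M\to Y$ is birational.
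\end{proof}

\section{Classification}\label{sec:classification}

\subsection{Statement}
In this section, $G$ is simply connected, and either exceptional or of rank at least $9$. We ignore trivial summands of $\bfN$. Let $N_f$ be the number of summands isomorphic to $\bfV$ or $\bfV^*$.

For $Sp(2n)$, let $u$ be the number of copies of the irreducible part of $\bigwedge^2\bfV$. For $SL(n)$, let $u$ be the number of copies of $\bigwedge^2\bfV$, $\operatorname{Sym}^2\bfV$ and their duals. In that case, we also add $8$ to $N_f$ for each symmetric square or its dual. This convention accounts for the weights $2\phi_i$ in \eqref{eq:IMS}.

\begin{table}[ht]
\centering\small
\begin{tabular}{l|l|l}
Group and matter & $\cF\geq0$ & $\cF$ vanishes at some $\phi\neq 0$\\ \hline
$SL(n)$, $u=0$ & $N_f+2|\kappa|\leq2n+4$ & $(N_f,|\kappa|)=(2n+4,0)$\\
$SL(n)$, $u=1$ & $N_f+2|\kappa|\leq n+6$ & $(N_f,|\kappa|)=(n+6,0)$\\
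 & or $N_f+2|\kappa|=n+8$, $N_f\leq8$ & $(N_f,|\kappa|)=(8,n/2)$\\
$SL(n)$, $u=2$ & $N_f+2|\kappa|\leq8$ & $(N_f,|\kappa|)=(8,0)$\\
 & or $N_f+2|\kappa|=10$, $N_f\leq7$ & $(N_f,|\kappa|)=(7,3/2)$\\
$Sp(2n)$, $u=0$ & $N_f\leq2n+6$ & $N_f=2n+6$\\
$Sp(2n)$, $u=1$ & $N_f\leq8$ & $N_f=8$\\
$Spin(n)$ & $N_f\leq n-2$ & $N_f=n-2$\\
$G_2$ & $N_f\leq6$ & $N_f=6$\\
$F_4,\ E_6,\ E_7,\ E_8$ & $N_f\leq3,\ 4,\ 3,\ 0$ & never\\
any $G$, $\bfN=\fg$ & $\kappa=0$ & always
\end{tabular}
\medskip
\caption{The theories with non-negative prepotential. No other summands of $\bfN$ occur.}\label{table}
\end{table}

\begin{Theorem}\label{thm:classification}
We have $\cF\geq0$ exactly for the theories in Table~\ref{table}, and $\M$ is trivial for all other theories.

For the theories in the last column, $\cF$ vanishes at a non-zero point and $\M$ is never superconformal. For every choice of masses, it is integrable for a suitable coupling.

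For the remaining theories in the table, $\cF>0$ away from $0$, and $\M$ is superconformal for all masses and couplings.
\end{Theorem}

\subsection{Proof}
We first show that $\cF\geq0$ forces the theory to be in the table. Proposition~\ref{prop:necessary} then shows that $\M$ is trivial for all other theories.

For each theory in the table, we find a coweight $\lambda$ as in Corollary~\ref{cor:sufficient} with $\tau_\lambda\geq0$. This gives $\cF\geq0$ by Lemma~\ref{lem:positivity}. We then check the following.
\begin{itemize}
\item Outside the last column, $\tau_\lambda$ is definite on $\fz_\lambda$. So $\M$ is superconformal by Corollary~\ref{cor:sufficient}, and $\cF>0$ by Proposition~\ref{prop:necessary}.
\item In the last column, $\cF$ vanishes at an explicit non-zero point, and $H^0(\sG_\lambda)\neq0$ for some coupling. So $\M$ is never superconformal, and it is not trivial for that coupling. By Theorem~\ref{thm:trichotomy}, it is then integrable.
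\end{itemize}

\subsubsection{The possible summands}
Let $h$ be the dual Coxeter number. One root takes the value $2$ on $\theta$, and $2h-4$ roots take the value $1$. The twist does not contribute to $\cF(\theta)$, because $-\theta\in W\theta$. Hence
\begin{equation}\label{eq:Ftheta}
6\cF(\theta)=2h+4-\sum_{\chi\in\bfN}\chi(\theta)_+^3 .
\end{equation}
If $\cF\geq0$, then the Dynkin index $\sum\chi(\theta)_+^2$ of $\bfN$ is at most $2h+4$.

Normalize long roots to have squared length $2$. The irreducible representation $V_\mu$ has index $(\mu,\mu+2\rho)\dim V_\mu/\dim\fg$, and this increases when a dominant weight is added to $\mu$. For our groups, the bound leaves only $\fg$ and the representations counted by $N_f$ and $u$. The nearest misses are:
\begin{itemize}
\item $\bigwedge^3\C^{10}$, of index $28>24$;
\item the traceless symmetric square for $Spin(n)$, of index $2n+4>2n$;
\item a half-spin representation of $Spin(18)$, of index $64>36$;
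\item the 27-dimensional representation of $G_2$, of index $18>12$.
\end{itemize}

\subsubsection{Adjoint matter}
If $\bfN$ contains $\fg$, then \eqref{eq:Ftheta} forces $\bfN=\fg$. The function $\cF$ is then odd, so it is non-negative only when it is zero. Take $\lambda=\theta$, so that $\tau_\theta=0$. Outside type $A$, we have $\fz_\theta=\R\theta$, and Lemma~\ref{lem:theta}(2) applies.

For $SL(n)$, we have $\deg\bk=0$, so we may change the coupling to make $\bk=[q]-[q']$. Let $m$ be the mass. The weights $\sum_\alpha\alpha(\theta)_+\alpha$ and $\sum_{\chi\in\bfV}\chi(\theta)\chi$ are $n$ times and $1$ times the highest root. So $L_\theta$ is trivial when $q-q'=-nm$. Since $L_\theta$ is even, it then has an invariant section.

From now on, we assume that $\bfN$ does not contain $\fg$.

\subsubsection{Types other than $A$}
Take $\lambda=\theta$, except for $Spin(n)$. For that group, $\bfN$ and $\bfV$ factor through $SO(n)$, so Remark~\ref{rem:isogeny} lets us pass to $SO(n)$. We then take the minuscule coweight $\lambda=(1,0,\dots,0)$.

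In every case, $\fz_\lambda=\R\lambda$ and $\tau_\lambda(\lambda)=6\cF(\lambda)$. The group $W_\lambda$ acts irreducibly on $\lambda^\perp$, so $\tau_\lambda$ is a multiple of the inner product there. Formula \eqref{eq:tau} gives:
\[
\begin{array}{c|c|c}
G & 6\cF(\lambda) & \tau_\lambda|_{\lambda^\perp}\text{, up to a positive factor}\\ \hline
Sp(2n) & 2n+6-u(2n-2)-N_f & 1-u\\
Spin(n) & n-2-N_f & 1\\
G_2 & 12-2N_f & 10-N_f\\
F_4 & 22-6N_f & 5-N_f\\
E_6 & 28-6N_f & 6-N_f\\
E_7 & 40-12N_f & 4-N_f\\
E_8 & 64 & 1
\end{array}
\]
For the exceptional groups, the last column is found by taking the trace on $\lambda^\perp$. A root or weight $\chi$ with $\chi(\theta)=1$ contributes $|\chi|^2-\frac12$ to this trace, with the sign given in \eqref{eq:tau}.

The condition $\cF(\lambda)\geq0$ is exactly the one in Table~\ref{table}, and it implies that the last column above is non-negative. If $\cF(\lambda)>0$, then $\tau_\lambda$ is definite on $\fz_\lambda$. If $\cF(\lambda)=0$, then Lemma~\ref{lem:theta}(2) applies.

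\subsubsection{Type $A$}
Let $G=SL(n)$ with $n\geq10$. Then
\[6\cF(\phi)=\sum_{i<j}|\phi_i-\phi_j|^3-\frac u2\sum_{i<j}|\phi_i+\phi_j|^3-\frac{N_f}2\sum_i|\phi_i|^3+\kappa\sum_i\phi_i^3 .\]

Suppose first that $u\geq3$. Put $l=\lfloor n/2\rfloor$, and let $\phi$ have $l$ entries equal to $1$, $l$ entries equal to $-1$, and any remaining entry $0$. Then $6\cF(\phi)\leq8l^2-12l(l-1)<0$. So we may assume that $u\leq2$.

Take $\lambda=\theta=(1,0,\dots,0,-1)$, and put $c=n+2-u(n-2)/2-N_f/2$. For $x\in\LT_\R$, we have
\begin{equation}\label{eq:tauA}
\tau_\theta(x)=(c+\kappa)x_1^2+(c-\kappa)x_n^2+u(x_1+x_n)^2+(2-u)\sum_{1<i<n}x_i^2 .
\end{equation}
This form takes integer values on coroots, so $c\pm\kappa\in\Z$. Thus $j=|\kappa|-c$ is an integer. We evaluate $\cF$ at three points, choosing each sign so that the Chern--Simons term is non-positive:
\begin{align*}
6\cF(\theta)&=2c,\\
\tfrac{6}{n-1}\,\cF\big(\pm(1,\dots,1,1-n)\big)&=4n+u(n-2)(n-4)-N_f-jn(n-2),\\
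6\cF\big(\pm(1,1,0,\dots,0,-2)\big)&=14-2N_f\qquad\text{if }u=2\text{ and }j=1.
\end{align*}
The second expression is negative if $j\geq2$, or if $j=1$ and $u=0$. It equals $8-N_f$ if $j=u=1$. So $\cF\geq0$ leaves three possibilities, which are those of Table~\ref{table}:
\[|\kappa|\leq c;\qquad\quad j=1,\ u=1,\ N_f\leq8;\qquad\quad j=1,\ u=2,\ N_f\leq7 .\]

Assume that one of them holds. On the orthogonal complement of $\fz_\theta$, the form \eqref{eq:tauA} is $2-u\geq0$ times the inner product. On $\fz_\theta$, with coordinates $x_1$ and $x_n$, its matrix is
\[\begin{pmatrix}c+\kappa+b&b\\ b&c-\kappa+b\end{pmatrix},\qquad b=u+\frac{2-u}{n-2}>0 .\]
This form is positive on the line $x_1=x_n$, which is the orthogonal complement of $\theta$ in $\fz_\theta$. In the three cases, its determinant is, respectively,
\[c^2-\kappa^2+2bc,\qquad \frac{8-N_f}{n-2},\qquad 7-N_f .\]
So $\tau_\theta\geq0$. It is definite on $\fz_\theta$ unless $c=0$, $N_f=8$ or $N_f=7$, respectively. These exceptions are the entries in the last column of Table~\ref{table}. For each of them, $\cF$ vanishes at the corresponding one of our three points. The kernel of $\tau_\theta$ on $\fz_\theta$ is then a line not orthogonal to $\theta$, so Lemma~\ref{lem:theta}(2) applies. This completes the proof of Theorem~\ref{thm:classification}. \qed

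\begin{thebibliography}{GHKK}
\small

\bibitem[ABL]{ABL} S.~Alexandrov, S.~Banerjee and P.~Longhi, \emph{Rigid limit for hypermultiplets and five-dimensional gauge theories}, arXiv:1710.10665.

\bibitem[AH]{AH} G.~Arutyunov and L.~Hardi, \emph{Elliptic spin Ruijsenaars--Schneider integrable models from 5d $\mathcal N=1$ gauge theories}, arXiv:2608.17837.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[BL]{BL} C.~Birkenhake and H.~Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[BZ]{BZ} L.~Bhardwaj and G.~Zafrir, \emph{Classification of 5d $\mathcal N=1$ gauge theories}, arXiv:2003.04333.

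\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[FMP]{FMP} M.~Finkelberg, M.~Matviichuk and A.~Polishchuk, \emph{Elliptic zastava}, J. Algebraic Geom. 32 (2023).

\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[GMS]{GMS} O.~Ganor, D.~Morrison and N.~Seiberg, \emph{Branes, Calabi--Yau spaces, and toroidal compactification of the $N=1$ six-dimensional $E_8$ theory}, Nuclear Phys. B 487 (1997).

\bibitem[HV]{HV} B.~Haghighat and S.~Vandoren, \emph{Five-dimensional gauge theory and compactification on a torus}, arXiv:1107.2847.

\bibitem[HW]{HW} C.~Hacon and P.~Wang, \emph{Termination of the K\"ahler MMP with scaling}, arXiv:2611.29683.

\bibitem[IMS]{IMS} K.~Intriligator, D.~Morrison and N.~Seiberg, \emph{Five-dimensional supersymmetric gauge theories and degenerations of Calabi--Yau spaces}, Nuclear Phys. B 497 (1997).

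\bibitem[JKVZ]{JKVZ} P.~Jefferson, H.-C.~Kim, C.~Vafa and G.~Zafrir, \emph{Towards classification of 5d SCFTs: single gauge node}, arXiv:1705.05836.

\bibitem[LA]{LA} \emph{Log abundance via pluricanonical nonvanishing}, preprint, arXiv:2612.25116.

\bibitem[Loo]{Loo} E.~Looijenga, \emph{Root systems and elliptic curves}, Invent. Math. 38 (1976).

\bibitem[Mat]{Mat} D.~Matsushita, \emph{On fibre space structures of a projective irreducible symplectic manifold}, Topology 38 (1999); addendum, Topology 40 (2001).

\bibitem[Nam]{Nam} Y.~Namikawa, \emph{Extension of 2-forms and symplectic varieties}, J. Reine Angew. Math. 539 (2001).

\bibitem[NNR]{NNR} B.~Nazzal, A.~Nedelin and S.~Razamat, \emph{Minimal $(D,D)$ conformal matter and generalizations of the van Diejen model}, arXiv:2106.08335.

\bibitem[OAI]{OAI} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, and the accompanying preprints on abundance, 2026, \texttt{github.com/openai/math}.

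\bibitem[Rai]{Rai} E.~Rains, \emph{Elliptic double affine Hecke algebras}, SIGMA 16 (2020).

\bibitem[Sei]{Sei} N.~Seiberg, \emph{Five dimensional SUSY field theories, non-trivial fixed points and string dynamics}, Phys. Lett. B 388 (1996).

\bibitem[Web]{Web} B.~Webster, \emph{On the geometry of Coulomb branches}, arXiv:2607.15177.

\end{thebibliography}
\end{document}
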